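\documentclass[12pt]{article}
\usepackage{latexsym,amsmath,amssymb}
\newcommand{\id}{{\bf 1}}
\newcommand{\el}{{\cal L}}
\newcommand{\cK}{{\cal K}}
\newcommand{\fl}{\operatorname{fl}}
\newcommand{\Ext}{\operatorname{Ext}}

\begin{document}

\centerline{\bf A metric syzygy theorem for flat Banach spaces}

\vspace{1cm}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\bf Abstract.} The metrically flat Banach spaces are the spaces $L_1(\mu)$. The topologically flat ones form the much larger class of $\el_1$--spaces. We show that the second class is obtained from the first in finitely many steps: $X$ is an $\el_1$--space if and only if there is an exact sequence
$$
0\to X\to L_1(\mu_0)\to\dots\to L_1(\mu_n)\to0 .
$$
The length is controlled by the norm. If $X$ is $\lambda$--flat, then at most $\lambda-1$ applications of the operation $X\mapsto X^{**}/X$ give a space that is complemented in its second dual.

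This estimate is exact. For a separable $\el_1$--space that is not complemented in its second dual, the best flatness constant over all equivalent norms is an integer, namely its pure injective dimension plus one. The same method shows that every space with local unconditional structure and finite cotype has a finite pure resolution by Banach lattices.

\bigskip
\centerline{\bf Introduction: Statement of the results; discussion}

\bigskip
The basic homological properties of Banach modules have two versions. The topological version asks only for bounded morphisms, while the metric (or extreme) version keeps track of their norms; see Helemskii~\cite{he}. How far apart are the two? The question is substantial already when the base algebra is the scalar field, and the descriptions of modules obtained in~\cite{he} rest on that case.

For projectivity the answer is classical. The extremely projective Banach spaces are the spaces $l_1(\Lambda)$ (Grothendieck~\cite{gro}), and every topologically projective Banach space is isomorphic to one of them (K\"othe~\cite{ko}). For flatness the analogue of K\"othe's theorem is false. In this paper we find the statement that replaces it.

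All spaces are Banach spaces, and all operators are bounded. The scalars may be real or complex, except that lattices are real and $C^*$--algebras are complex. We write $J_X:X\to X^{**}$ for the canonical embedding and $\simeq$ for isomorphism. A {\it coisometry} is an operator that maps the open unit ball onto the open unit ball. An {\it $L_1$--space} is a space isometric to $L_1(\mu)$ for some measure $\mu$.

\medskip
{\bf Definition I.} A space $X$ is {\it $\lambda$--flat} if, for every isometric embedding $i:E\to F$ and every $u$ in the projective tensor product $X\widehat\otimes E$, we have $\|u\|\le\lambda\|(\id\otimes i)u\|$. It is {\it flat} if it is $\lambda$--flat for some $\lambda$. The least such $\lambda$ is the {\it flatness constant} $\fl(X)$.

\medskip
The $1$--flat, or extremely flat, spaces are the $L_1$--spaces~\cite{gro}. The flat spaces are the $\el_1$--spaces of Lindenstrauss and Pe\l czy\'nski, and every $\el_{1,\lambda}$--space is $\lambda$--flat~\cite{lp,lr}. (Recall that $X$ is an $\el_{1,\lambda}$--space if each finite-dimensional subspace of $X$ lies in a subspace that is $\lambda$--isomorphic to some $l_1^n$.)

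There are many flat spaces. Set $D_0:=L_1[0,1]$, and let $D_{n+1}$ be the kernel of a coisometry $l_1\to D_n$. Lindenstrauss~\cite{li1,li2} showed that these spaces are flat and pairwise non-isomorphic, and that $D_1$ is not complemented in its second dual. Johnson and Lindenstrauss~\cite{jl} found a continuum of flat subspaces of $l_1$, as well as a separable flat space with the Radon--Nikod\'ym property that does not embed in $l_1$.

The known results in the opposite direction concern constants close to $1$. For such $\lambda$, an infinite-dimensional $\el_{1,\lambda}$--subspace of $l_1$ is isomorphic to $l_1$ (Zippin~\cite{zi}; see also Dor~\cite{dor}), and an $\el_{1,\lambda}$--subspace of an $L_1$--space is complemented (Alspach and Johnson~\cite{aj}). We need two more definitions to say what happens for arbitrary $\lambda$.

\medskip
{\bf Definition II.} An operator $i:X\to Y$ is a {\it pure embedding} if $ri=J_X$ for some operator $r:Y\to X^{**}$. A short exact sequence is {\it pure} if its first map is a pure embedding. A {\it resolution of $X$ of length $n$} is an exact sequence
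$$
0\to X\to L_0\stackrel{\partial_0}{\longrightarrow}L_1\stackrel{\partial_1}{\longrightarrow}\dots\longrightarrow L_n\stackrel{\partial_n}{\longrightarrow}0.\eqno(1)
$$
It is {\it pure} if all the sequences $0\to\ker\partial_k\to L_k\to\operatorname{im}\partial_k\to0$ are pure.

\medskip
The range of a pure embedding is what is often called a locally complemented subspace.

\medskip
{\bf Definition III.} A space is {\it pure injective} if it is complemented in its second dual. Set $RX:=X^{**}/X$. The {\it pure injective dimension} $d(X)$ is the least $n\ge0$ for which $R^nX$ is pure injective. If there is no such $n$, then $d(X):=\infty$.

\medskip
Homological dimensions of Banach spaces, including the pure injective one, were first considered by Wodzicki~\cite{wo}; see also~\cite{ccg}. He observed that the {\it projective} dimension of a flat space is either zero or infinite. The pure injective dimension behaves quite differently.

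\medskip
{\bf Theorem I.} {\it For every flat space $X\ne0$ we have
$$
d(X)\le\fl(X)-1 .
$$
A space is flat if and only if it has a finite resolution by $L_1$--spaces. If $X$ is flat and not pure injective, the least length of such a resolution is $d(X)$. If, in addition, $X$ is separable, there is a resolution of this length all of whose terms are $L_1[0,1]$.}

\medskip
Thus the device used by Lindenstrauss is universal. Start with an $L_1$--space and pass, finitely many times, to the kernel of a surjection from an $L_1$--space. Every $\el_1$--space arises in this way.

The inequality in Theorem I compares an isomorphic invariant with an isometric one. It becomes an equality when the norm is chosen well.

\medskip
{\bf Theorem II.} {\it Let $X$ be a separable flat space that is not pure injective. Then
$$
\min\{\fl(Y):Y\simeq X\}=1+d(X)=1+\max\{n:\Ext^n(L_1[0,1],X)\ne0\}.
$$
For an arbitrary flat $X\ne0$, the number $1+d(X)$ is the minimum of $\fl(Y)$ over all $Y\simeq X\oplus L$, where $L$ runs over the $L_1$--spaces. All positive integers occur: $\fl(D_n)=1+d(D_n)=n+1$.}

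\medskip
Here $\Ext^n$ is the Yoneda functor in the category of Banach spaces, as in~\cite{ccg}.

The method is not confined to flat spaces. A Banach lattice of finite cotype is complemented in its second dual. The space $D_1$ shows that this fails for spaces that are lattices only locally. It remains true, however, up to a finite resolution. We use local unconditional structure in the sense of Gordon and Lewis. A space $X$ has it exactly when $X^{**}$ is isomorphic to a complemented subspace of a Banach lattice~\cite{fjt}.

\medskip
{\bf Theorem III.} {\it (i) Let $X$ have local unconditional structure and finite cotype. Then $d(X)<\infty$, and $X$ has a finite pure resolution by Banach lattices of finite cotype.

(ii) Let $X\ne0$, and let the identity operator of $X^*$ factor through a $C^*$--algebra, the product of the two norms being at most $\lambda$. Then $d(X)\le\lambda-1$, and $X$ has a finite pure resolution by preduals of von Neumann algebras.}

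\medskip
We note three consequences.

\medskip
{\bf Corollary.} {\it (i) If $\fl(X)<2$, in particular if $X$ is an $\el_{1,\lambda}$--space with $\lambda<2$, then $X$ is isomorphic to a complemented subspace of an $L_1$--space. If such an $X$ has the Radon--Nikod\'ym property, then $X\simeq l_1(\Lambda)$ for some set $\Lambda$. Both assertions fail when $\fl(X)=2$.

(ii) There is no $\lambda$ such that every separable $\el_1$--space is isomorphic to an $\el_{1,\lambda}$--space. No space with local unconditional structure and finite cotype, whatever its density, contains complemented copies of all separable $\el_1$--spaces.

(iii) Let $0\to X\to L_0\to L_1\to\dots$ be an infinite exact sequence in which the $L_k$ are $L_1$--spaces and all kernels are flat. Then the kernel in $L_k$ is complemented for every $k\ge\fl(X)-1$. If all the $L_k$ are projective, then all kernels are complemented.}

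\medskip
Assertion (i) extends Zippin's theorem to the largest possible range of flatness constants. Assertion (ii) contrasts with the case $1<p<\infty$, where $L_p[0,1]$ contains complemented copies of all separable $\el_p$--spaces~\cite{lp,lr}. Assertion (iii) is a Banach space counterpart of the theorem of Benson and Goodearl on periodic flat modules~\cite{bg}.

Finite cotype alone does not suffice in Theorem III: the $l_1$--sum of all the $D_n$ is a subspace of $l_1$ with $d=\infty$. Our method says nothing about spaces without finite cotype, such as $c_0$. It also does not classify the flat spaces with $d=0$, which are the complemented subspaces of $L_1$--spaces.

The main step is Theorem 2.2. We attach to a space a variant of the flatness constant in which operators factoring through an $L_1$--space are ignored. We then embed the space in an $L_1$--space so that this constant is smaller by one for the quotient. Section 1 contains standard material, and the results above are deduced in Section 3.

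\bigskip
\centerline{\bf 1. Preparatory facts}

\bigskip
The facts in this section are known in substance. We include proofs because the exact constants matter. A space $Z$ is {\it $\lambda$--injective} if every operator into $Z$ extends to every superspace of its domain, with the norm multiplied by at most $\lambda$. The dual of an $L_1$--space is $1$--injective.

\medskip
{\bf Proposition 1.1.} {\it The following are equivalent:

(a) $X$ is $\lambda$--flat;

(b) $X^*$ is $\lambda$--injective;

(c) $J_X=\beta\alpha$, where $\alpha:X\to L$, $\beta:L\to X^{**}$, $L$ is an $L_1$--space and $\|\alpha\|\|\beta\|\le\lambda$.}

\smallskip
PROOF. The dual of $X\widehat\otimes E$ is the space of operators $E\to X^*$, so (a) and (b) are equivalent by the Hahn--Banach theorem. Assume (b). Take an isometric embedding $j:X^*\to l_\infty(\Lambda)$ and a left inverse $r$ with $\|r\|\le\lambda$. Then $L:=l_\infty(\Lambda)^*$, $\alpha:=r^*J_X$ and $\beta:=j^*$ satisfy (c). Conversely, (c) gives $\id_{X^*}=\alpha^*\beta^*J_{X^*}$. This is a factorization through the $1$--injective space $L^*$, and (b) follows. $\Box$

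\medskip
A pure embedding is bounded below. An operator $i$ is a pure embedding exactly when $i^*$ has a right inverse. Indeed, $ri=J_X$ gives the right inverse $r^*J_{X^*}$, and a right inverse $e$ gives $r:=e^*J_Y$.

Dual spaces are pure injective, and so are complemented subspaces and finite sums of pure injective spaces. A pure embedding of a pure injective space $X$ has a left inverse, namely $r$ followed by a projection of $X^{**}$ onto $X$.

\medskip
{\bf Proposition 1.2.} {\it (i) $d(X\oplus Y)=\max\{d(X),d(Y)\}$.

(ii) If $0\to X\stackrel{i}{\to}I\to Q\to0$ is pure and $I$ is pure injective, then $d(Q)=\max\{d(X)-1,0\}$.}

\smallskip
PROOF. If $Z$ is pure injective, then $RZ$ is isomorphic to a complemented subspace of $Z^{**}$, so it is pure injective too. Hence $d(RX)=\max\{d(X)-1,0\}$. Since $R(X\oplus Y)\simeq RX\oplus RY$, we also get (i).

For (ii) we use Schanuel's argument. Take $r:I\to X^{**}$ with $ri=J_X$. Let $s:X^{**}\to I$ be $i^{**}$ followed by a projection onto $I$, so that $sJ_X=i$. Consider the subspace $G:=\{(J_Xx,ix):x\in X\}$ of $X^{**}\oplus I$. The automorphism $(\xi,a)\mapsto(\xi-ra,a)$ takes $G$ onto $0\oplus iX$. The automorphism $(\xi,a)\mapsto(\xi,a-s\xi)$ takes $G$ onto $J_XX\oplus0$. Passing to quotients, we get $X^{**}\oplus Q\simeq RX\oplus I$. By (i), $d(Q)=d(RX)$. $\Box$

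\medskip
{\bf Proposition 1.3.} {\it Let $L$ be an $L_1$--space, $Z$ a flat space and $\tau:L\to Z$ a surjection with kernel $X$. Then $X$ is flat, and its inclusion in $L$ is pure. If $\tau$ is a coisometry, then $\fl(X)\le1+\fl(Z)$.}

\smallskip
PROOF. The quotient norm on $Z$ is equivalent to the given one, so we may assume that $\tau$ is a coisometry. Then $X^\perp\subseteq L^*$ is isometric to $Z^*$. By Proposition 1.1 there is a projection $P$ of $L^*$ onto $X^\perp$ with $\|P\|\le\fl(Z)$. The operator $\id-P$ induces a right inverse of the restriction map $L^*\to X^*=L^*/X^\perp$, of norm at most $1+\fl(Z)$. So the inclusion is pure. Since $L^*$ is $1$--injective, $X^*$ is $(1+\fl(Z))$--injective. $\Box$

\bigskip
\centerline{\bf 2. Lowering the constant by one}

\bigskip
Fix $1\le p<\infty$. We call a class $\cK$ of spaces a {\it $p$--class} if it contains $0$, is closed under finite and countable $l_p$--sums, and has the following property. For every $N\in\cK$ there is a closed subspace $N_s\subseteq N^{**}$, itself belonging to $\cK$, such that $N^{**}=J_NN\oplus N_s$ and
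$$
\|a\|^p+\|z\|^p\le\|J_Na+z\|^p;\qquad a\in N,\ z\in N_s.\eqno(2)
$$
In particular, the members of $\cK$ are pure injective.

Recall that a Banach lattice is {\it $p$--concave with constant $1$} if $\sum\|x_k\|^p\le\|(\sum|x_k|^p)^{1/p}\|^p$ for all finite families of its elements.

\medskip
{\bf Proposition 2.1.} {\it The $L_1$--spaces form a $1$--class, and so do the preduals of von Neumann algebras. The Banach lattices that are $p$--concave with constant $1$ form a $p$--class.}

\smallskip
PROOF. Stability under sums is immediate in each case. If $N$ is the predual of a von Neumann algebra $M$, then $N^{**}=M^*$ is the $l_1$--sum of the normal and the singular functionals. The singular functionals form the predual of a central summand of $M^{**}$; see~\cite[IV.1.1]{hww}. For an $L_1$--space, $N^{**}$ is again an $L_1$--space, $N$ is a band in it, and we take the complementary band as $N_s$.

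Now let $N$ be a lattice that is $p$--concave with constant $1$. It has finite cotype, so it does not contain $c_0$, and therefore it is a projection band in $N^{**}$ \cite[1.f.3, 1.c.4]{lt}. Let $N_s$ be the complementary band. By the duality between convexity and concavity \cite[1.d.4]{lt}, $N^{**}$ is $p$--concave with constant $1$, and hence so is $N_s$. Applying the concavity inequality to two disjoint elements gives (2). $\Box$

\medskip
Fix a $p$--class $\cK$. For a space $X$, consider all representations
$$
J_X=\beta\alpha+J_X\beta'\alpha',\eqno(3)
$$
where $L,M\in\cK$ and
$$
X\stackrel{\alpha}{\longrightarrow}L\stackrel{\beta}{\longrightarrow}X^{**},\qquad
X\stackrel{\alpha'}{\longrightarrow}M\stackrel{\beta'}{\longrightarrow}X .
$$
Let $\gamma(X)$ be the infimum of $\|\alpha\|\|\beta\|$ over these representations, and $\infty$ if there are none. The norms of $\alpha'$ and $\beta'$ are not counted. For the class of $L_1$--spaces, Proposition 1.1 gives $\gamma(X)\le\fl(X)$.

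\medskip
{\bf Theorem 2.2.} {\it Let $c>1$ and $\gamma(X)<c$. Then there is a pure exact sequence
$$
0\to X\stackrel{i}{\longrightarrow}N\stackrel{\tau}{\longrightarrow}Q\to0
$$
with $N\in\cK$ and $\gamma(Q)^p\le c^p-1$. If $c^p<2$, this sequence splits.}

\smallskip
PROOF. Choose a representation (3) with $\|\beta\|\le1$ and $\|\alpha\|<c$. Set $N:=L\oplus_pM$ and $ix:=(\alpha x,\alpha'x)$. We may replace $\alpha',\beta'$ by $\delta\alpha',\delta^{-1}\beta'$ for any $\delta>0$. Taking $\delta$ small, we arrange that $\|i\|<c$. The operator
$$
r:N\to X^{**}:(a,m)\mapsto\beta a+J_X\beta'm
$$
satisfies $ri=J_X$, so $i$ is a pure embedding. Let $Q:=N/iX$, and let $\tau$ be the quotient map.

\medskip
{\bf Lemma.} {\it There are operators $T:Q\to Q$, $S:Q\to N_s$ and $\sigma:Q\to N$ such that
$$
\id_Q-T=\tau\sigma,\qquad J_QT=-\tau^{**}S,\eqno(4)
$$
and
$$
\|Ty\|^p+\|Sy\|^p\le\|i\|^p\|y\|^p;\qquad y\in Q.\eqno(5)
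$$}

Proof of the lemma. Decompose the operator $i^{**}r:N\to N^{**}$ as
$$
i^{**}r=J_NT_0+S_0,\qquad T_0:N\to N,\quad S_0:N\to N_s .
$$
Since $i^{**}ri=i^{**}J_X=J_Ni$, we have $T_0i=i$ and $S_0i=0$. Hence the operators $\tau T_0$, $S_0$ and $\id_N-T_0$ vanish on $iX$, and we can define $T,S,\sigma$ by
$$
T\tau=\tau T_0,\qquad S\tau=S_0,\qquad\sigma\tau=\id_N-T_0 .
$$
Then $\tau\sigma\tau=(\id_Q-T)\tau$. Also, $\tau i=0$ gives
$$
0=\tau^{**}i^{**}r=J_Q\tau T_0+\tau^{**}S_0=(J_QT+\tau^{**}S)\tau .
$$
As $\tau$ is surjective, (4) follows.

For $m\in M$ we have $i^{**}r(0,m)=J_Ni\beta'm$. Therefore $S_0(0,m)=0$ and $\tau T_0(0,m)=0$. Now let $y=\tau(a,m)$. Then $Ty=\tau T_0(a,0)$ and $Sy=S_0(a,0)$, so (2) gives
$$
\|Ty\|^p+\|Sy\|^p\le\|T_0(a,0)\|^p+\|S_0(a,0)\|^p\le\|i^{**}\beta a\|^p\le\|i\|^p\|(a,m)\|^p .
$$
Taking the infimum over all representatives $(a,m)$ of $y$, we get (5).

\medskip
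{\bf The end of the proof of Theorem 2.2.} Set $t:=c^{-p}<1$. By (5), $\|T\|\le\|i\|<c$, so $\|tT\|<1$. Put
$$
U:=(\id_Q-tT)^{-1}=\sum_{k=0}^\infty t^kT^k .
$$
Since $\id_Q-tT=(1-t)T+(\id_Q-T)$, the equalities (4) give
$$
J_Q=-(1-t)\tau^{**}SU+J_Q\tau(\sigma U).\eqno(6)
$$
The second summand has the form of the second summand in (3), with $N$ in the role of $M$. We factor the first summand through the countable $l_p$--sum $l_p(N_s)\in\cK$. Define
$$
\alpha_1:Q\to l_p(N_s):y\mapsto(c^{-k}ST^ky)_{k\ge0},
$$
$$
\beta_1:l_p(N_s)\to Q^{**}:(z_k)_{k\ge0}\mapsto-(1-t)\,\tau^{**}\sum_{k=0}^\infty(tc)^kz_k .
$$

To estimate $\alpha_1$, set $b_k:=c^{-(k-1)p}\|T^ky\|^p$. Applying (5) to $T^ky$ gives
$$
c^{-kp}\|ST^ky\|^p\le c^{-kp}\bigl(c^p\|T^ky\|^p-\|T^{k+1}y\|^p\bigr)=b_k-b_{k+1}.
$$
Summing over $k$, we get $\|\alpha_1y\|^p\le b_0=c^p\|y\|^p$. Thus $\|\alpha_1\|\le c$.

Next we estimate $\beta_1$. If $p=1$, then $tc=1$ and $\|\beta_1\|\le1-t$. If $p>1$ and $q$ is the conjugate exponent, then $(tc)^q=c^{(1-p)q}=t$. H\"older's inequality gives $\|\beta_1\|\le(1-t)(1-t)^{-1/q}$. In both cases $\|\beta_1\|\le(1-t)^{1/p}$.

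Clearly $\beta_1\alpha_1=-(1-t)\tau^{**}SU$. So (6) is a representation of the form (3) for $Q$, and
$$
\gamma(Q)^p\le\|\alpha_1\|^p\|\beta_1\|^p\le c^p(1-t)=c^p-1 .
$$

Finally, suppose that $c^p<2$. Then (6) gives $\|\id_Q-\tau\sigma U\|=\|\beta_1\alpha_1\|<1$. Hence $\tau\sigma U$ is invertible, and $\tau$ has a right inverse. $\Box$

\medskip
{\small {\bf Remark.} Two ingredients of this proof have classical sources. Comparing the second dual of a subspace with the decomposition $N^{**}=N\oplus N_s$ is a standard tool for subspaces of $L$--embedded spaces, developed by Godefroy and Li; see~\cite[Chapter IV]{hww}. The map $\alpha_1$ imitates the embedding used in the Sz.-Nagy--Foia\c{s} model of a Hilbert space contraction, with $S$ in the role of the defect operator.}

\medskip
We now iterate Theorem 2.2.

\medskip
{\bf Proposition 2.3.} {\it Let $m\ge0$ be an integer with $\gamma(X)^p<m+2$. Then $d(X)\le m$, and $X$ has a pure resolution of length $\max\{d(X),1\}$ by members of $\cK$. If $d(X)=0$, then $X\oplus W\simeq W$ for some $W\in\cK$.}

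\smallskip
PROOF. We first show, by induction on $m$, that there are pure sequences
$$
0\to X_k\to L_k\to X_{k+1}\to0;\qquad 0\le k<m,\eqno(7)
$$
where $X_0=X$, $L_k\in\cK$, and $X_m$ is isomorphic to a complemented subspace of a member of $\cK$. Choose $c>\max\{1,\gamma(X)\}$ with $c^p<m+2$, and apply Theorem 2.2. If $m=0$, the resulting sequence splits, which is what we need. If $m\ge1$, then $\gamma(Q)^p<(m-1)+2$, and the induction hypothesis applies to $X_1:=Q$.

Write $d:=d(X)$. By Proposition 1.2, $d(X_k)=\max\{d-k,0\}$ for $k\le m$. Since $X_m$ is pure injective, $d\le m$. Moreover, $X_d$ is isomorphic to a complemented subspace of some $L\in\cK$. For $d=m$ we have just proved this. For $d<m$ it holds because $X_d$ is pure injective and purely embedded in $L_d$.

Write $L\simeq X_d\oplus Z$ and set $W:=l_p(L)\in\cK$. Then
$$
W\simeq l_p(X_d)\oplus l_p(Z)\simeq X_d\oplus W,
$$
and likewise $W\simeq Z\oplus W$. If $d=0$, this gives the last assertion, and also a split resolution $0\to X\to L\oplus_pW\to Z\oplus W\simeq W\to0$. If $d\ge1$, replace the sequence (7) with $k=d-1$ by the pure sequence
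$$
0\to X_{d-1}\to L_{d-1}\oplus_pW\to X_d\oplus W\simeq W\to0,
$$
and splice it with the preceding ones. This is a pure resolution of length $d$. $\Box$

\bigskip
\centerline{\bf 3. The proof of Theorems I, II and III}

\bigskip
We begin with a separable reduction.

\medskip
{\bf Proposition 3.1.} {\it If a separable space $X$ has a resolution of length $n\ge1$ by $L_1$--spaces, then it has one of the same length all of whose terms are $L_1[0,1]$.}

\smallskip
PROOF. Write the resolution as in (1) and identify $X$ with $\ker\partial_0$. There is a constant $K$ with the following property: for $1\le k\le n$ and $a\in L_k$ we can choose $b(a)\in L_{k-1}$ such that
$$
\|b(a)\|\le K\|a\|,\qquad\|a-\partial_{k-1}b(a)\|\le K\|\partial_ka\|.\eqno(8)
$$
Indeed, by the open mapping theorem there is $a'\in L_k$ with $\partial_ka'=\partial_ka$ and with norm at most a fixed multiple of $\|\partial_ka\|$. The same theorem lifts $a-a'\in\ker\partial_k$ to $L_{k-1}$ with control of the norm.

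Every separable subset of an $L_1$--space lies in a separable closed sublattice. So we can construct increasing sequences $E_k^1\subseteq E_k^2\subseteq\dots$ of separable closed sublattices of $L_k$ with the following properties:

(a) $X\subseteq E_0^1$;

(b) $\partial_kE_k^j\subseteq E_{k+1}^{j+1}$ for $k<n$;

(c) for $k\ge1$, $b(a)\in E_{k-1}^{j+1}$ for all $a$ in a countable dense subset of $E_k^j$.

\noindent Let $E_k$ be the closure of $\bigcup_jE_k^j$. The $E_k$ are separable $L_1$--spaces, and they form a subcomplex whose kernel in $E_0$ is $X$.

Let $k\ge1$ and $0\ne z\in E_k\cap\ker\partial_k$. Take $a$ as in (c), close enough to $z$. Then (8) gives $\|b(a)\|\le2K\|z\|$ and $\|z-\partial_{k-1}b(a)\|\le\|z\|/2$. The remainder again lies in $E_k\cap\ker\partial_k$. Repeating this step and summing the resulting series, we get $z\in\partial_{k-1}E_{k-1}$. So the subcomplex is a resolution of $X$.

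Finally, for each $k=0,\dots,n-1$, add to it the identity map of $L_1[0,1]$, placed in degrees $k$ and $k+1$. It remains to note that $E\oplus L_1[0,1]\simeq L_1[0,1]$ for every separable $L_1$--space $E$. $\Box$

\bigskip
{\bf The proof of Theorem I}

\medskip
Let $X\ne0$ be flat, so that $\fl(X)\ge1$. Take the $1$--class of $L_1$--spaces and $m:=\lfloor\fl(X)\rfloor-1$. Then $\gamma(X)\le\fl(X)<m+2$. Proposition 2.3 gives $d(X)\le m\le\fl(X)-1$ and a resolution of length $\max\{d(X),1\}$.

Conversely, let (1) be a resolution by $L_1$--spaces. Apply Proposition 1.3 repeatedly, starting from the flat space $L_n$. We see that all the kernels, including $X$, are flat, and that the resolution is pure. Proposition 1.2 then gives $d(X)\le n$. This proves the characterization of flat spaces and the statement about the least length. The separable case follows from Proposition 3.1. $\Box$

\bigskip
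The next proposition supplies the norms needed for Theorem II.

\medskip
{\bf Proposition 3.2.} {\it Let $X$ have a resolution of length $n$ by $L_1$--spaces. Then $X\oplus l_1(\Lambda)$ is isomorphic to an $(n+1)$--flat space for some set $\Lambda$. If the terms of the resolution are separable, $\Lambda$ can be taken at most countable.}

\smallskip
PROOF. For $n=0$ there is nothing to prove. For $n\ge1$ we have an exact sequence $0\to X\to L_0\to Q\to0$, where $Q$ has a resolution of length $n-1$. By induction, $Q\oplus l_1(\Lambda')\simeq Y$ for some $n$--flat space $Y$. Hence the $L_1$--space $L:=L_0\oplus_1l_1(\Lambda')$ has a surjection $u:L\to Y$ with $\ker u\simeq X$. Multiplying $u$ by a scalar, we may assume that $\|u\|\le1$.

Choose a coisometry $v:l_1(\Lambda)\to Y$, with $\Lambda$ at most countable if $Y$ is separable. Then
$$
\tau:L\oplus_1l_1(\Lambda)\to Y:(a,b)\mapsto ua+vb
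$$
is a coisometry. By Proposition 1.3, $\ker\tau$ is $(n+1)$--flat. Since $l_1(\Lambda)$ is projective, $v=uh$ for some operator $h:l_1(\Lambda)\to L$. The map $(a,b)\mapsto(a+hb,b)$ is an isomorphism of $\ker\tau$ onto $\ker u\oplus l_1(\Lambda)$. $\Box$

\bigskip
{\bf The proof of Theorem II}

\medskip
Let $X\ne0$ be flat and $d:=d(X)$. If $Y\simeq X\oplus L$ for an $L_1$--space $L$, possibly zero, then $d(Y)=d$ by Proposition 1.2. So $\fl(Y)\ge d+1$ by Theorem I. This value is attained for a suitable $L$: use Proposition 2.3 if $d=0$, and Theorem I with Proposition 3.2 if $d\ge1$.

Now let $X$ be separable and $d\ge1$. Take a resolution (1) of length $d$ with all terms equal to $L_1[0,1]$. By Proposition 3.2, $X\oplus l_1(\Lambda)$ is isomorphic to a $(d+1)$--flat space for some at most countable $\Lambda$. Every infinite-dimensional $\el_1$--space contains a complemented copy of $l_1$ \cite[Proposition 7.3]{lp}. Hence $X\oplus l_1(\Lambda)\simeq X$, which proves the first equality.

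For the second equality we use the Lindenstrauss lifting principle in the following form \cite[Theorem 4.1(4)]{ccg}: if $F$ is an $\el_1$--space and $I$ is complemented in its second dual, then $\Ext^n(F,I)=0$ for all $n\ge1$. Put $F:=L_1[0,1]$ and $X_k:=\ker\partial_k$, so that $X_0\simeq X$ and $X_d=F$. The long exact sequences give
$$
\Ext^{n+1}(F,X_k)\cong\Ext^n(F,X_{k+1});\qquad n\ge1,\ 0\le k<d .
$$
Therefore $\Ext^n(F,X)\cong\Ext^{n-d}(F,F)=0$ for $n>d$, and $\Ext^d(F,X)\cong\Ext^1(F,X_{d-1})$. The last group contains the class of $0\to X_{d-1}\to L_{d-1}\to F\to0$. This class is non-zero, because $d(X_{d-1})=1$ and so $X_{d-1}$ is not complemented in $L_{d-1}$.

It remains to consider the spaces $D_n$. The computation of their dimension is essentially contained in~\cite{li2,wo}. By Proposition 1.3, the sequences $0\to D_{n+1}\to l_1\to D_n\to0$ are pure, and $\fl(D_n)\le n+1$. Suppose that some $D_{n+1}$ is pure injective. Then its sequence splits, so $D_n$ is isomorphic to a complemented subspace of $l_1$ and is pure injective as well. Descending, we find that $L_1[0,1]$ embeds in $l_1$. This is impossible, since $l_1$ has the Schur property and $L_1[0,1]$ does not. Hence $d(D_{n+1})\ge1$, and Proposition 1.2 gives $d(D_{n+1})=d(D_n)+1$. So $d(D_n)=n$, and Theorem I gives $\fl(D_n)\ge n+1$. $\Box$

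\bigskip
{\bf The proof of Theorem III}

\medskip
(i) We use the following theorem of Figiel, Johnson and Tzafriri \cite[\S2]{fjt}; see also \cite[\S5]{ht}. A complemented subspace of a Banach lattice that has finite cotype (equivalently, does not contain the spaces $l_\infty^n$ uniformly) is isomorphic to a complemented subspace of a Banach lattice of finite cotype. This applies to $X^{**}$, which has the same cotype as $X$.

A lattice of finite cotype is $p$--concave for some $p<\infty$, and it has an equivalent lattice norm with concavity constant $1$ \cite[1.f.9, 1.d.8]{lt}. Thus $J_X$ factors through a member of the $p$--class of lattices from Proposition 2.1. So $\gamma(X)<\infty$ for this class, and Proposition 2.3 applies. All members of the class have finite cotype.

(ii) Let $\id_{X^*}=vu$, where $u:X^*\to B$, $v:B\to X^*$, $B$ is a $C^*$--algebra and $\|u\|\|v\|\le\lambda$. Then $J_X=u^*(v^*J_X)$ is a factorization through $B^*$, the predual of the von Neumann algebra $B^{**}$. So $\gamma(X)\le\lambda$ for the $1$--class of preduals. Apply Proposition 2.3 with $m:=\lfloor\lambda\rfloor-1$. $\Box$

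\bigskip
{\bf The proof of the Corollary}

\medskip
(i) The first assertion is Proposition 2.3 with $m=0$. By the theorem of Lewis and Stegall~\cite{ls}, a complemented subspace of an $L_1$--space with the Radon--Nikod\'ym property is isomorphic to some $l_1(\Lambda)$. The space $D_1\subseteq l_1$ has this property and satisfies $\fl(D_1)=2$, but it is not pure injective.

(ii) By Theorem II, every space isomorphic to $D_n$ has flatness constant at least $n+1$. If a space $X$ contains complemented copies of all the $D_n$, then $d(X)=\infty$ by Proposition 1.2(i). Theorem III excludes this for the spaces in question.

(iii) Let $X_k$ be the kernel in $L_k$. By Proposition 1.3 the sequences $0\to X_k\to L_k\to X_{k+1}\to0$ are pure. By Proposition 1.2 and Theorem I, $X_k$ is pure injective for $k\ge\fl(X)-1$, and hence it is complemented in $L_k$.

Now let all the $L_k$ be projective. If $X_{k+1}$ is complemented in $L_{k+1}$, then it is projective, so the sequence ending in $X_{k+1}$ splits and $X_k$ is complemented in $L_k$. Descending induction completes the proof. $\Box$

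\end{document}
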